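# A proof of the Factorial Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the linear functional on $\mathbb C[x_1,\dots,x_n]$ with $L(x^a)=a_1!\cdots a_n!$. We prove, for every $n$, that $L(f^m)=0$ for all large $m$ only if $f=0$. This settles the Factorial Conjecture of van den Essen, Wright and Zhao. We also prove Zhao's integral conjecture for all polytopes with polynomial weights. The proofs use mixed Hodge modules.

## 1. Introduction

The *radical* of a subspace $V$ of a commutative algebra is the set of $f$ with $f^m\in V$ for all large $m$. The subspace is a *Mathieu subspace* if, for every such $f$ and every $g$, we have $gf^m\in V$ for all large $m$ [Z2, §2].

One of the motivating problems of the theory [Z2, §1.1] is Zhao's conjecture that the complex polynomials with integral zero against a positive measure on an open subset of $\mathbb R^n$ form a Mathieu subspace. The main cases are the weights of the classical orthogonal polynomials [Z1, Conjectures 3.2 and 3.5]. For the Laguerre weight, the integral is
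$$L(h)=\int_{\mathbb R_{\ge0}^n}h(x)\,e^{-x_1-\cdots-x_n}\,dx .$$
The **Factorial Conjecture** [EWZ, Conjecture 4.2] asserts that $L(f^m)=0$ for all $m\ge1$ implies $f=0$.

### Previous results

Van den Essen, Wright and Zhao [EWZ] proved the Factorial Conjecture for $n=1$ and for several special families. These include sums of two monomials, and monomials times polynomials with nonzero constant term. Edo and van den Essen [EE] proposed a stronger form, of which Rocks [Ro] proved special cases. Liu and Sun [LS] proved the conjecture for homogeneous polynomials in two variables.

The moment problem on an interval was solved by Pakovich and Muzychuk [PM]. Partial results in several variables are in [FPYZ]. To my knowledge, the Factorial Conjecture was open for every $n\ge2$, and Zhao's conjecture was open for polytopes of dimension at least two.

Many neighbouring conjectures are now known to be false. After Alpöge's counterexample to the Jacobian conjecture, Long disproved the Gaussian Moments Conjecture in dimensions $n\ge3$ [Lo1] and the Mathieu conjecture for $SU(2)$ [Lo2]. Wilson [W] proved the Gaussian conjecture for $n=2$ using the one-variable Factorial Conjecture, and noted that the multivariate case was unavailable.

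### New results

**Theorem 1 (Factorial Conjecture).** *Let $n\ge1$ and $f\in\mathbb C[x_1,\dots,x_n]$. If $L(f^m)=0$ for all sufficiently large $m$, then $f=0$.*

**Theorem 2.** *Let $\Omega\subset\mathbb R^a$ be a finite union of $a$-dimensional convex polytopes, and let $b\ge0$. Let $f,g\in\mathbb C[x_1,\dots,x_a,y_1,\dots,y_b]$ with $f\ne0$. If*
$$\int_{\Omega\times\mathbb R_{\ge0}^b}g\,f^m\,e^{-y_1-\cdots-y_b}\,dx\,dy$$
*vanishes for all sufficiently large $m$, then it vanishes for all $m\ge0$.*

So if the weight $g\,e^{-\sum y_j}$ has nonzero total mass, the polynomials of integral zero have radical $\{0\}$, and hence form a Mathieu subspace. This proves Zhao's conjecture for polytopes with polynomial weights. It also proves it for all products of Laguerre, Jacobi and simplex weights with nonnegative integer parameters.

The shape of the domain matters. On the upper half of the unit disc, all positive powers of $(x_1+ix_2)^2$ have integral zero.

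Both theorems follow from the next one.

**Theorem 3.** *Let $f_1,\dots,f_r,g_1,\dots,g_r\in\mathbb C[x_1,\dots,x_n]$ with every $f_i\neq0$, and put*
$$a_m=\sum_{i=1}^rL(g_if_i^m).$$
*If $a_m=0$ for all $m\ge1$, then $a_0=0$.*

### Outline

We encode the moments in a mixed Hodge module on the plane with coordinates $t=f(x)$ and $s=x_1+\dots+x_n$. We then divide by the elements whose moments all vanish.

If $a_m=0$ for $m\geq1$, the class of the integrand in this quotient is supported on $t=0$. It then lies in a submodule built from untwisted constant Hodge modules.

On the other hand, the vanishing cycle of a polynomial volume form along $f=0$ can only come from infinity, and everything coming from infinity carries a Tate twist. These two facts force the class to be zero.

Studying moments at the fibre $f=0$ goes back to Duistermaat and van der Kallen [DK]. The factor $e^{-s}$ is treated in §4, using the de Rham realization of exponential mixed Hodge structures [KS].

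## 2. Theorem 3 implies Theorems 1 and 2

First, if $a_m=0$ for all large $m$, then $a_m=0$ for all $m\ge0$. Otherwise, take the largest $k$ with $a_k\ne0$ and apply Theorem 3 with $g_if_i^k$ in place of $g_i$. Theorem 1 is the case $r=1$, $g_1=1$.

For Theorem 2, cut $\Omega$ into simplices $\Delta_1,\dots,\Delta_r$ with disjoint interiors. Let $d$ bound the degrees of $f$ and $g$ in $x$. Write $f$ and $g$ as polynomials $F_i(\xi,y)$ and $G_i(\xi,y)$, homogeneous of degree $d$ in the barycentric coordinates $\xi_0,\dots,\xi_a$ of $\Delta_i$. Each $F_i$ is nonzero. Dirichlet's formula
$$\int_{\Delta_i}\xi^k\,dx=a!\operatorname{vol}(\Delta_i)\,\frac{k_0!\cdots k_a!}{(|k|+a)!}$$
gives
$$(d(m+1)+a)!\int_{\Omega\times\mathbb R_{\ge0}^b}gf^me^{-\sum y_j}\,dx\,dy=\sum_{i=1}^r a!\operatorname{vol}(\Delta_i)\,L(G_iF_i^m).$$
The first paragraph now applies.

The rest of the paper proves Theorem 3.

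## 3. Results used

All varieties and $\mathscr D$-modules are complex algebraic, and regularity includes regularity at infinity. On affine varieties we identify modules with their global sections. Regular holonomic modules have finite length. They are stable under subquotients, duality, exterior products, direct and inverse images [HTT], and nearby and vanishing cycles.

**(D1) Regular $b$-functions** (Kashiwara–Kawai [KK]; see also [La]). Let $u$ be a section of a regular holonomic module on the plane with coordinates $(t,v)$. Analytically near each point of $v=0$, there is an equation
$$b(v\partial_v)u=v\,Q(t,v,\partial_t,v\partial_v)u,$$
where $b$ is a nonzero polynomial and $Q$ has order at most $\deg b$.

**(D2) Semisimplicity** (Mochizuki [Mo]; Kashiwara's conjecture). The cohomology modules of the direct image of a semisimple holonomic module under a projective morphism of smooth varieties are semisimple. Regularity is not required.

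We also use Saito's mixed Hodge modules [S1, S2]. A script letter $\mathcal M$ denotes a mixed Hodge module, and $M$ its underlying regular holonomic left module.

**(H1) Formalism.** The category $\mathrm{MHM}(X)$ is abelian, and $\mathcal M\mapsto M$ is exact and faithful. The derived categories have the six operations and a duality $\mathbb D$, compatible with those of $\mathscr D$-modules. Morphisms are strict for the Hodge filtration $F$. Exterior products carry the product filtration. The module underlying $\operatorname{gr}^W\mathcal M$ is semisimple.

We index $F$ as for the corresponding right modules. Thus, for $X$ smooth of dimension $d$, the first nonzero step of $\mathbb Q^H_X[d]$ is $F_{-d}$, and
$$\mathbb D(\mathbb Q_X^H[d])=\mathbb Q_X^H[d](d),\qquad F_p(M(k))=F_{p-k}M .$$

**(H2) The $V$-filtration** [S1, §3.1; S2, §2]. For $\mathcal M$ on $X\times\mathbb A^1_t$, the module $M$ has a decreasing, exhaustive filtration $V^\alpha M$, indexed discretely by $\mathbb Q$. It has these properties:

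- $tV^\alpha\subset V^{\alpha+1}$ and $\partial_tV^\alpha\subset V^{\alpha-1}$;
- $\partial_tt-\alpha$ is nilpotent on $\operatorname{gr}^\alpha_VM$;
- $t:V^\alpha\to V^{\alpha+1}$ is bijective for $\alpha>0$.

It follows that
$$\ker(t:M\to M)\ \xrightarrow{\ \sim\ }\ \ker(t:\operatorname{gr}^0_VM\to\operatorname{gr}^1_VM).\tag{1}$$

The unipotent vanishing and nearby cycle functors $\phi$ and $\psi$ are exact. The modules underlying $\phi\mathcal M$ and $\psi\mathcal M$ are $\operatorname{gr}^0_VM$ and $\operatorname{gr}^1_VM$. Up to a nonzero constant, multiplication by $t$ underlies a morphism
$$\operatorname{var}:\phi\mathcal M\to(\psi\mathcal M)(-1).$$
Moreover $F_p\psi\mathcal M=F_{p-1}\operatorname{gr}_V^1M$, and $\mathbb D\psi\mathcal M\cong(\psi\mathbb D\mathcal M)(-1)$ [S2, 2.6].

**(H3) The lowest Hodge step** [S1, 3.2.2–3.2.3]. If $M$ has no nonzero quotient supported on $t=0$, then
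$$F_pM=\sum_{j\ge0}\partial_t^j\,(F_{p-j}M\cap V^{>0}M).$$
In particular, the first nonzero step of $F$ lies in $V^{>0}M$.

**(H4) Projective direct images** [S1, 3.3.17; S2, 2.14]. Let $q:\mathbb P^n\times X\times\mathbb A^1_t\to X\times\mathbb A^1_t$ be the projection. Compute $q_*$ by the relative de Rham complex. Then
$$V^\alpha H^jq_*M=H^jq_*V^\alpha M,\qquad \operatorname{gr}_V^\alpha H^jq_*M=H^jq_*\operatorname{gr}_V^\alpha M .$$
For $\alpha=0$, the second identification underlies an isomorphism $\phi H^jq_*\mathcal M\cong H^jq_*\phi\mathcal M$.

**(H5) Homomorphisms** [S3, §2]. For $\mathcal P,\mathcal M\in\mathrm{MHM}(X)$, the space $\operatorname{Hom}_{\mathscr D}(P,M)$ is the complexification of a mixed Hodge structure $\underline{\operatorname{Hom}}(\mathcal P,\mathcal M)$. For every graded-polarizable mixed Hodge structure $U$,
$$\operatorname{Hom}_{\rm MHM}(U\otimes\mathcal P,\mathcal M)=\operatorname{Hom}_{\rm MHS}(U,\underline{\operatorname{Hom}}(\mathcal P,\mathcal M)),$$
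compatibly with the underlying maps. This is the adjunction for $R\Gamma(X,R\mathcal Hom(\mathcal P,\mathcal M))$, a complex with no cohomology in negative degrees.

## 4. Removing the exponential

Write $z=\partial_s$, and put
$$A=\mathbb C\langle t,\partial_t\rangle,\quad D_1=\mathbb C\langle s,z\rangle,\quad D=A\otimes D_1,\quad B=\mathbb C[z^{\pm1}],\quad \Lambda=A\otimes B.$$
The ring $\Lambda$ is Noetherian of finite global dimension, and $z$ is central in it. The localization $\widehat D=D[z^{-1}]=\bigoplus_{j\ge0}\Lambda s^j$ is an Ore extension of $\Lambda$. For a module $M$ over $D$ or $D_1$, put
$$\widehat M=M[z^{-1}],\qquad RM=M/(z-1)M=\widehat M/(z-1)\widehat M .$$
Thus $RM$ is the degree-zero direct image of $M\otimes e^{-s}$ along the $s$-line.

Let $H$ be a $D$-module and $E$ a $D_1$-module. A **trace** is a $D_1$-linear map $\lambda:H\to E$ with $\lambda(\partial_tH)=0$. Define
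$$K(\lambda)=\{u\in H:\lambda(t^mu)=0\text{ for all }m\ge0\}.$$
Since $\lambda(t^m\partial_tu)=-m\lambda(t^{m-1}u)$, this is the largest $A$-submodule of $\ker\lambda$. It is also a $D$-submodule. Define the $A$-submodule $K(R\lambda)\subset RH$ in the same way, using $R\lambda:RH\to RE$.

**Proposition 4.** *Let $H$ and $E$ be regular holonomic, with $z$ injective on $E$. Let $\lambda:H\to E$ be a trace. If $K(\lambda)=0$, then $K(R\lambda)=0$.*

In other words, setting $z=1$ creates no new relations among moments. The statement is analogous to Beukers's lifting theorem for values of $E$-functions [Be]. The proof needs four lemmas.

**Lemma 5.** *Let $M$ be a regular holonomic $D$-module, and let $u\in M[s^{-1}]$. Then there is a relation*
$$z^ku=\sum_{j=1}^Ns^{-j}c_ju,\qquad c_j\in A[z].\tag{2}$$
*The same holds for regular holonomic $D_1$-modules, with $c_j\in\mathbb C[z]$.*

*Proof.* Put $v=1/s$, $\vartheta=sz=-v\partial_v$ and $O=\mathbb C[t,v]$. The module $M[s^{-1}]$ is regular holonomic on $\operatorname{Spec}O$. Set
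$$M_k=\sum_{j<k}O\,\vartheta^ju+v\sum_{i+j\le k}O\,\partial_t^i\vartheta^ju .$$
The $O$-module $(M_k+O\vartheta^ku)/M_k$ is finitely generated and killed by $v$. Its support $\Sigma_k$ is therefore a closed subset of the line $v=0$.

Since $M_k+\vartheta M_k\subset M_{k+1}$, we have $\Sigma_{k+1}\subset\Sigma_k$. By (D1) and the faithful flatness of analytic local rings over algebraic ones, $\bigcap_k\Sigma_k=\emptyset$. So some $\Sigma_k$ is empty, which means that $\vartheta^ku\in M_k$.

Multiply this relation by $v^k$. Since $\vartheta^j$ is $s^jz^j$ plus a linear combination of the $s^lz^l$ with $l<j$, we obtain (2). For $D_1$-modules, omit $t$ throughout. ∎

**Lemma 6.**

(a) *If $M$ is regular holonomic over $D$ (resp. $D_1$), then $\widehat M$ is finitely generated over $\Lambda$ (resp. $B$).*

(b) *If a module over $\widehat D$ (resp. $D_1[z^{-1}]$) is finitely generated over $\Lambda$ (resp. $B$), then $z-1$ is injective on it.*

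(c) *The operator $z-1$ is injective on regular holonomic modules over $D$ or $D_1$. Hence $R$ is exact on these modules.*

*Proof.* We treat $D$; the case of $D_1$ is the same.

(a) Let $u\in M$. Multiplying (2) by a large power of $s$ gives an operator that annihilates $u$ in $M$. Its leading coefficient as a polynomial in $s$ is $z^k$, a unit of $\Lambda$. If its degree is $N'$, then $\widehat Du=\sum_{j<N'}\Lambda s^ju$. Apply this to finitely many generators of $M$.

(b) The $(z-1)$-power torsion is a $\widehat D$-submodule. It is finitely generated over $\Lambda$, so a single power $(z-1)^k$ kills it. If $k\geq1$, then $[(z-1)^k,s]=k(z-1)^{k-1}$ also kills it. By descending induction it is zero.

(c) The kernel of $z-1$ on $M$ injects into $\widehat M$. Apply (a), (b) and the snake lemma. ∎

**Lemma 7.** *If $P$ is a simple regular holonomic $D$-module, then $RP$ is a semisimple holonomic $A$-module.*

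*Proof.* Let $\overline P$ be the direct image of $P\otimes e^{-s}$ under $\mathbb A^2\hookrightarrow\mathbb A^1_t\times\mathbb P^1$. By (D2), it suffices to show that $\overline P$ is simple. Its restriction to $\mathbb A^2$ is simple, and it has no nonzero submodule supported on $s=\infty$. It remains to exclude quotients supported there.

On the chart $v=1/s$, the module $\overline P$ is $P[s^{-1}]$, with $\partial_s$ acting as $z-1$. In terms of this twisted action, $z=1-v^2\partial_v$. Let $D^0=\mathbb C[t,v]\langle\partial_t,v\partial_v\rangle$. Then $vD^0=D^0v$, and (2) shows that every section $u$ lies in $vD^0u$. Iterating gives $u\in D^0v^lu$ for all $l$. Hence $u$ maps to zero in every quotient supported on $v=0$. ∎

**Lemma 8.** *For regular holonomic $D$-modules $P$ and $H$, reduction modulo $z-1$ gives a surjection*
$$\operatorname{Hom}_\Lambda(\widehat P,\widehat H)\longrightarrow\operatorname{Hom}_A(RP,RH).$$

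*Proof.* The sequence $0\to\widehat H\xrightarrow{z-1}\widehat H\to RH\to0$ is exact. So it suffices to show that $z-1$ is injective on $\operatorname{Ext}^1_\Lambda(\widehat P,\widehat H)$.

Put $X^i=\operatorname{Ext}^i_\Lambda(\widehat P,\Lambda)$. Since $\widehat P$ is finitely generated over $\Lambda$,
$$\operatorname{Ext}^i_\Lambda(\widehat P,\widehat D)=\bigoplus_{j\ge0}X^is^j .$$
Apply $\operatorname{Ext}^\bullet_{\widehat D}(-,\widehat D)$ to the standard exact sequence for an Ore extension,
$$0\to\widehat D\otimes_\Lambda\widehat P\longrightarrow\widehat D\otimes_\Lambda\widehat P\to\widehat P\to0,\qquad d\otimes u\mapsto ds\otimes u-d\otimes su .$$
Left multiplication by $s$ on $\widehat D$ is right multiplication by $s$ plus $\operatorname{ad}s$, and $\operatorname{ad}s$ preserves each $\Lambda s^j$. So the induced endomorphism of $\bigoplus_jX^is^j$ is right multiplication by $s$ plus an operator preserving each summand. It is therefore injective with cokernel $X^i$. This gives isomorphisms of right $\Lambda$-modules
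$$X^i\cong\operatorname{Ext}^{i+1}_{\widehat D}(\widehat P,\widehat D)=\operatorname{Ext}^{i+1}_D(P,D)[z^{-1}].$$

As $P$ is holonomic on the plane, $X^i=0$ for $i\ne1$, and $X^1=P^\vee[z^{-1}]$ with $P^\vee=\operatorname{Ext}^2_D(P,D)$. Hence $\widehat P$ has projective dimension at most one over $\Lambda$. As $B$-modules,
$$\operatorname{Ext}^1_\Lambda(\widehat P,\widehat H)\cong X^1\otimes_\Lambda\widehat H\cong(P^\vee\otimes_{A[z]}H)[z^{-1}].$$

Let $P^*$ be the left module corresponding to $P^\vee$; it is regular holonomic. Then $P^\vee\otimes_{A[z]}H$ is the quotient of $P^*\boxtimes H$ by the images of
$$t_1-t_2,\qquad\partial_{t_1}+\partial_{t_2},\qquad\partial_{s_1}+\partial_{s_2}.$$
In the coordinates $(w_1,w_2,w_3,w_4)=(t_1-t_2,\,t_2,\,s_1,\,s_2-s_1)$, these operators are $w_1$, $\partial_{w_2}$ and $\partial_{w_3}$, and $z$ acts as $\partial_{w_4}$. The quotient is thus obtained by taking cohomology modules of one inverse image and two direct images. It is a regular holonomic module on the $w_4$-line. Lemma 6(a) and (b) finish the proof. ∎

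**Proof of Proposition 4.** Suppose $K(R\lambda)\ne0$. By Lemmas 6(c) and 7, $RH$ has a finite filtration with semisimple holonomic quotients $RP$, where $P$ runs through the composition factors of $H$. A simple submodule of $K(R\lambda)$ is therefore a quotient of some $RP$. So there is a nonzero $A$-linear map $h_1:RP\to RH$ with $R\lambda\circ h_1=0$.

Consider the map
$$\beta:\operatorname{Hom}_\Lambda(\widehat P,\widehat H)\to W:=\operatorname{Hom}_B(\widehat P/\partial_t\widehat P,\widehat E),\qquad h\mapsto\widehat\lambda\circ h .$$
Both sides are $D_1[z^{-1}]$-modules, with $s$ acting by $h\mapsto s\circ h-h\circ s$, and $\beta$ is linear for this action. The modules $P/\partial_tP$ and $E$ are regular holonomic, so $W$ is finitely generated over $B$. By Lemma 6(b), $z-1$ is injective on $\operatorname{coker}\beta$.

Lift $h_1$ to $h$ by Lemma 8. Then $\beta(h)$ takes values in $(z-1)\widehat E$. Since $z-1$ is injective on $\widehat E$, we get $\beta(h)\in(z-1)W$. By the previous paragraph, $\beta(h)=(z-1)\beta(h')$ for some $h'$.

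The map $h-(z-1)h'$ lies in $\ker\beta$, and it is nonzero because it lifts $h_1$. Its image is a nonzero $\Lambda$-submodule of $\widehat H$ killed by $\widehat\lambda$. Choose $u\in H$ whose image in $\widehat H$ is a nonzero element of this submodule. Since $E\to\widehat E$ is injective, $\lambda(t^mu)=0$ for all $m$. This contradicts $K(\lambda)=0$. ∎

## 5. Two lemmas on mixed Hodge modules

Let $p:\mathbb A^2\to\mathbb A^1$ be the projection $(t,s)\mapsto s$. The functor $H^0p_*$ is right exact, and on underlying modules it is $H\mapsto H/\partial_tH$. So a morphism $H^0p_*\mathcal H\to\mathcal E$ of mixed Hodge modules defines a trace $H\to E$.

**Lemma 9.** *If a trace $\lambda$ arises in this way, then $K(\lambda)$ underlies a mixed Hodge submodule of $\mathcal H$.*

*Proof.* Divide $\mathcal H$ by the largest mixed Hodge submodule killed by $\lambda$. We may then assume that $\lambda$ kills no nonzero mixed Hodge submodule, and we must show that $K(\lambda)=0$.

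Put $\mathcal P=\operatorname{gr}^W\mathcal H$ and $U=\underline{\operatorname{Hom}}(\mathcal P,\mathcal H)$. By (H5), evaluation $U\otimes\mathcal P\to\mathcal H$ is a morphism of mixed Hodge modules. Apply $H^0p_*$, compose with $\lambda$, and use (H5) again. This gives a morphism of mixed Hodge structures
$$U\to\underline{\operatorname{Hom}}(H^0p_*\mathcal P,\mathcal E),\qquad h\mapsto\lambda\circ h .$$
Let $U'$ be its kernel. The image of $U'\otimes\mathcal P$ in $\mathcal H$ is a mixed Hodge submodule killed by $\lambda$, so it is zero. Hence every $D$-linear map $P\to K(\lambda)$ is zero.

But $P$ is semisimple and has the same composition factors as $H$, so it surjects onto every simple submodule of $H$. Therefore $K(\lambda)=0$. ∎

To detect Tate twists, define
$$e(\mathcal M)=\min\{l:F_l(\mathbb D\mathcal M)\ne0\},\qquad e(0)=+\infty .$$
For a mixed Hodge structure, this is the least $l$ with $\operatorname{gr}_F^l\ne0$.

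**Lemma 10.**

(a) *If $0\to\mathcal M'\to\mathcal M\to\mathcal M''\to0$ is exact, then $e(\mathcal M)=\min(e(\mathcal M'),e(\mathcal M''))$.*

(b) *$e(\mathcal M(-1))=e(\mathcal M)+1$, and $e(\mathbb Q^H_\Pi[\dim\Pi])=0$ for every smooth irreducible closed subvariety $\Pi$.*

(c) *$e(H^jq_*\mathcal M)\ge e(\mathcal M)$ if $q$ is projective.*

(d) *$e(k_*\mathcal M)\ge e(\mathcal M)$ if $k$ is the inclusion of the complement of a smooth divisor.*

(e) *$e(\psi\mathcal M)\ge e(\mathcal M)$.*

*Proof.* Part (a) follows from strictness, and (b) from the conventions in (H1).

For (c), $q_*$ commutes with $\mathbb D$. With our indexing, the step $F_l$ of a filtered direct image is built from the steps $F_{l'}$ of the original module with $l'\le l$. So it vanishes when they do.

For (d), $\mathbb Dk_*\mathcal M=k_!\mathbb D\mathcal M$ has no nonzero quotient module supported on the divisor. By (H3), its first nonzero Hodge step lies locally in $V^{>0}$. The equation of the divisor acts injectively on $V^{>0}$, so this step has nonzero restriction to the complement.

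For (e), (H2) gives $F_l(\mathbb D\psi\mathcal M)\cong F_l\operatorname{gr}^1_V(\mathbb D\mathcal M)$. ∎

## 6. The module of moments

### The orthant

Let $j:\mathbb G_m\hookrightarrow\mathbb A^1$, and put $\mathcal N_1=j_!\mathbb Q^H_{\mathbb G_m}[1]$. There is an exact sequence
$$0\to\mathbb Q^H_{\{0\}}\to\mathcal N_1\to\mathbb Q^H_{\mathbb A^1}[1]\to0 .$$
The module $N_1$ is generated by the Heaviside function $Y$, with the single relation $x\partial Y=0$. It has the basis $x^lY$ ($l\ge0$), $\partial^lY$ ($l\ge1$). The operator $\partial$ is bijective on it, and $x^lY=l!\,\partial^{-l}Y$.

Along $x=0$ we have $V^{>0}N_1=\mathbb C[x]Y$, which maps isomorphically onto the quotient $\mathbb C[x]$ of $N_1$. By (H3), the first nonzero Hodge step of $N_1$ lies in $\mathbb C[x]Y$. By strictness, it maps onto a nonzero Hodge step of $\mathbb C[x]$, which is all of $\mathbb C[x]$. So it equals $\mathbb C[x]Y$.

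Put $\mathcal N=\mathcal N_1^{\boxtimes n}$, and write $Y$ again for the product generator. Then:

- **(N1)** The composition factors of $\mathcal N$ are the $\mathbb Q^H_\Pi[\dim\Pi]$, for the coordinate subspaces $\Pi\subset\mathbb A^n$. In particular $e(\mathcal N)=0$.
- **(N2)** The first nonzero Hodge step of $N$ is $\mathbb C[x_1,\dots,x_n]Y$.
- **(N3)** $N$ has no nonzero quotient supported on a proper closed subset.

To see (N3), note that $N$ is simple on the torus. Such a quotient would therefore be supported off the torus. This is impossible, because $N$ is the $!$-extension from the torus.

Let $\ell(x)=x_1+\dots+x_n$ and $\mathcal E=H^0\ell_*\mathcal N$. As a $\mathbb C[z]$-module,
$$E=N[z]\Big/\sum_\nu(\partial_{x_\nu}-z)N[z]\ \cong\ \mathbb C[z^{\pm1}],\qquad[x^aY]\longmapsto a_1!\cdots a_n!\,z^{-|a|}.$$
So $z$ is injective on $E$, and $RE\cong\mathbb C$, with $[hY]\mapsto L(h)$.

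For a coordinate subspace $\Pi$ of dimension $d\ge1$, we have $\ell_*\mathbb Q^H_\Pi[d]=\mathbb Q^H_{\mathbb A^1}[d]$. By (N1), every composition factor of $\mathcal E$ is therefore $\mathbb Q^H_{\{0\}}$ or $\mathbb Q^H_{\mathbb A^1}[1]$. Consequently
$$e(\mathcal E')=0\quad\text{for every nonzero mixed Hodge submodule }\mathcal E'\subset\mathcal E.\tag{3}$$

### The integrand

Fix $f_i$ and $g_i$ as in Theorem 3, and put $\theta=\partial_tt$. The next proposition does not assume that any moment vanishes.

**Proposition 11.** *There exist $\mathcal H\in\mathrm{MHM}(\mathbb A^2)$, a morphism $\lambda:H^0p_*\mathcal H\to\mathcal E$, an element $u\in H$, a polynomial $b$ with $b(0)=1$, and a mixed Hodge submodule $\mathcal Z\subset\phi\mathcal H$, such that:*

(i) *the class of $\lambda(t^mu)$ in $RE\cong\mathbb C$ is $a_m$, for every $m\geq 0$;*

(ii) *$b(\theta)u\in V^0H$, and its class in $\operatorname{gr}^0_VH$ lies in $Z$;*

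(iii) *$e(\mathcal Z)\ge1$.*

*Proof.* Consider the maps
$$\mathbb A^n\xrightarrow{\ \iota_i\ }\mathbb A^n\times\mathbb A^2\xrightarrow{\ k\ }\mathbb P^n\times\mathbb A^2\xrightarrow{\ q\ }\mathbb A^2,\qquad\iota_i(x)=(x,f_i(x),\ell(x)),$$
where $k$ is the open inclusion and $q$ the projection. We use the same letters for the restrictions of $k$ and $q$ to $t=0$. Put
$$\mathcal G=\bigoplus_{i=1}^rk_*\iota_{i*}\mathcal N,\qquad\mathcal H=H^0q_*\mathcal G .$$
By (N1) and Lemma 10, $e(\mathcal G)\ge0$.

*Step 1: the trace.* We have $\iota_{i*}N=N[\partial_t,z]$. In this module, $t(w\otimes1)=f_iw\otimes1$, and $\partial_{x_\nu}$ acts as $\partial_{x_\nu}-(\partial f_i/\partial x_\nu)\partial_t-z$. The $i$-th summand of $H$ is the quotient by the images of these $n$ operators. Dividing further by the image of $\partial_t$ gives $E$.

This identification underlies the isomorphism $H^0p_*\mathcal H\cong\mathcal E^{\oplus r}$ that comes from $p\circ(f_i,\ell)=\ell$ and the right exactness of affine direct images. Let $\lambda$ be its composite with the sum map to $\mathcal E$. Let $u\in H$ be the class of $(g_iY\otimes1)_i$. Then
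$$\lambda(t^mu)=\sum_i[g_if_i^mY],$$
which proves (i).

*Step 2: vanishing cycles at infinity.* Let
$$\mathcal T=\ker(\phi\mathcal G\to k_*k^*\phi\mathcal G).$$
Its underlying module consists of the sections of $\operatorname{gr}^0_VG$ supported on the hyperplane at infinity.

By (1), the kernel of $t$ on $\operatorname{gr}^0_VG$ is isomorphic to a subsheaf of $G$. The sheaf $G$ has no nonzero section supported at infinity. Hence $\operatorname{var}$ embeds $\mathcal T$ into $(\psi\mathcal G)(-1)$, and Lemma 10 gives $e(\mathcal T)\ge1$.

Let $\mathcal Z$ be the image of
$$H^0q_*\mathcal T\to H^0q_*\phi\mathcal G=\phi\mathcal H .$$
Lemma 10(a) and (c) give (iii).

*Step 3: the integrand has no vanishing cycle at finite distance.* Let $\omega$ be the pullback of the canonical bundle of $\mathbb P^n$. Since $G$ is a direct image under $k$, the element
$$\sigma=dx_1\wedge\dots\wedge dx_n\otimes(g_iY\otimes1)_i$$
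is a global section of $\omega\otimes G$. This sheaf is the top term of the relative de Rham complex, and the class of $\sigma$ in $H$ is $u$.

Since $f_i\ne0$, (N3) and Kashiwara's equivalence show that $\iota_{i*}N$ has no nonzero quotient supported on $t=0$. By (N2), $g_iY\otimes1$ lies in its first nonzero Hodge step. So (H3) gives
$$\sigma|_{\mathbb A^n\times\mathbb A^2}\in\omega\otimes V^{>0}G.\tag{4}$$

On all of $\mathbb P^n\times\mathbb A^2$, we have $\sigma\in\omega\otimes V^{-c}G$ for some $c\geq0$. By (H2), there is a polynomial $b$, with all roots in $[-c,0)$, such that $b(\theta)V^{-c}G\subset V^0G$. Normalize it so that $b(0)=1$.

Then $b(\theta)\sigma$ is a global section of $\omega\otimes V^0G$. By (4), its image in $\omega\otimes\operatorname{gr}^0_VG$ vanishes away from infinity. That image is therefore a section of $\omega\otimes T$. Taking classes in the direct image and using (H4) proves (ii). ∎

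## 7. Proof of Theorem 3

Take the data of Proposition 11. By Lemma 9, we may replace $\mathcal H$ by its quotient by $K(\lambda)$, and $u$ and $\mathcal Z$ by their images. Properties (i)–(iii) persist. Now $K(\lambda)=0$, so Proposition 4 gives $K(R\lambda)=0$.

Assume that $a_m=0$ for all $m\ge1$. Let $\bar u$ be the class of $u$ in $RH$. By (i), $t\bar u\in K(R\lambda)$, so
$$t\bar u=0 .$$
In particular $\theta\bar u=0$, and $u'=b(\theta)u$ also has class $\bar u$ in $RH$.

**The part supported on $t=0$.** Let $i$ be the inclusion of the line $t=0$. Write the largest mixed Hodge submodule of $\mathcal H$ supported on this line as $i_*\mathcal S$, where $\mathcal S=H^0i^!\mathcal H$. Then
$$S=\ker(t:H\to H)\subset V^0H,\qquad\mathcal S=\phi\,i_*\mathcal S\subset\phi\mathcal H .$$

The morphism $\mathcal S=H^0p_*i_*\mathcal S\to\mathcal E$ induced by $\lambda$ is injective. Indeed, an element killed by both $t$ and $\lambda$ lies in $K(\lambda)=0$.

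By (3), every nonzero mixed Hodge submodule of $\mathcal S$ therefore has $e=0$. By (iii) and Lemma 10(a), every mixed Hodge submodule of $\mathcal Z$ has $e\ge1$. Hence
$$\mathcal S\cap\mathcal Z=0\quad\text{in }\phi\mathcal H.\tag{5}$$

**The class $\bar u$ comes from $S$.** The sequence $0\to i_*S\to H\to H[t^{-1}]$ is exact and consists of regular holonomic modules. By Lemma 6(c), the $t$-power torsion of $RH$ is $R(i_*S)=\mathbb C[\partial_t]\otimes RS$. The kernel of $t$ on this module is $RS$. Since $t\bar u=0$, we can write
$$u'=w+(z-1)y,\qquad w\in S,\quad y\in H .$$

Both $u'$ and $w$ lie in $V^0H$. Each $\operatorname{gr}^\alpha_VH$ is a regular holonomic $D_1$-module, so $z-1$ is injective on it. It follows that $y\in V^0H$.

**Conclusion.** Put $C=(\operatorname{gr}^0_VH)/Z$. By (ii), the class of $u'$ in $C$ is zero. So the class of $w$ lies in $(z-1)C$, and $w$ maps to zero in $RC$.

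By (5), the map $S\to C$ is injective. By Lemma 6(c), so is $RS\to RC$. Thus $w\in(z-1)S$, and $\bar u=0$. By (i),
$$a_0=R\lambda(\bar u)=0 .\qquad∎$$

## 8. Further consequences

**Corollary 12.** *If every $f_i$ is nonconstant, then the sequence $a_m=\sum_iL(g_if_i^m)$ is either identically zero or satisfies no linear recurrence with constant coefficients.*

*Proof.* Suppose the sequence is nonzero and is killed by a nonzero polynomial in the shift operator. Choose such a polynomial of least degree, and write it as $(X-c)Q(X)$. Then
$$\sum_iL\big(g_iQ(f_i)f_i^m\big)=\gamma c^m\qquad(m\ge0)$$
for some $\gamma\ne0$, where $0^0=1$. By the binomial theorem, the polynomials $f_i-c$ and $g_iQ(f_i)$ contradict Theorem 3. ∎

**Corollary 13.** *For all $n$ and $d$ there is an integer $M$ with the following property. If $f$ is a polynomial of degree at most $d$ in $n$ variables over a field of characteristic zero, and $L(f^m)=0$ for $1\le m\le M$, then $f=0$.*

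*Proof.* The $L(f^m)$ are polynomials over $\mathbb Q$ in the coefficients of $f$. For some $M$, the first $M$ of them generate the same ideal as all of them. Embed the field generated by the coefficients of $f$ into $\mathbb C$, and apply Theorem 1. ∎

The argument gives no explicit value of $M$. It does not address the Strong Factorial Conjecture of [EE], or Laguerre and Jacobi weights with non-integer parameters.
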